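\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\kind}{K_3^{\mathrm{ind}}(F)}
\newcommand{\I}{\mathcal{I}}
\newcommand{\RP}{\mathcal{RP}}
\newcommand{\an}[1]{\langle #1\rangle}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\half}{[\tfrac12]}
\newcommand{\e}{\epsilon}

\title{The third integral homology of $\SL_2$ of a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
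We determine $H_3(\SL_2(F),\Z)$ for every number field $F$. The kernel of the map onto $\kind$ is a direct sum of cyclic groups, one for each finite place $v$. The summand at $v$ has order $q_v+1$, where $q_v$ is the order of the residue field, and $a\in F^\times$ acts on it as $(-1)^{v(a)}$. No prime is inverted, and there is no hypothesis on the class group, the units or the real places of $F$.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a number field with $r_2$ complex places. For $n\geq3$ the group $H_3(\SL_n(F),\Z)$ is $\kind$ (see \cite{HT} and \cite[Section 1]{HQ}). By work of Levine and of Merkurjev and Suslin \cite{Lev,MS}, this is $\Z^{r_2}\oplus\Z/w_2(F)$, where $w_2(F)$ is the order of $H^0(F,\Q/\Z(2))$. The case $n=2$ lies below the stable range. Sah, following Lichtenbaum, drew attention to it as an open problem already for $F=\Q$ \cite[pp.~307--8]{Sah}.

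The stabilization map $H_3(\SL_2(F),\Z)\to\kind$ is onto \cite{HT}. Its kernel $H_3(\SL_2(F),\Z)_0$ is torsion \cite{BY}, and $F^\times$ acts on it through conjugation by $\GL_2(F)$. Hutchinson showed that it is not finitely generated \cite{HR}. In \cite{HQ} he proved that for $F=\Q$ it becomes $\bigoplus_p\Z/(p+1)$ after $2$ is inverted. He asked what happens over $\Z$, what happens for other number fields, and whether global units act trivially \cite[Remarks 1.1, 1.2]{HQ}. Cuitun Coronado \cite{Cor} extended the calculation over $\Z\half$ to the norm-Euclidean imaginary quadratic fields (for $\Q(i)$, modulo the action of units). Both proofs use a Euclidean algorithm. At the prime $2$ there are exact sequences which, under various hypotheses, compare the third homology with a refined Bloch group \cite{MT,TP}, but they do not determine either group for a number field.

We give the complete answer. For a finite place $v$ and an abelian group $A$, let $A\{v\}$ denote $A$ with $a\in F^\times$ acting as $(-1)^{v(a)}$.

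\begin{thm}\label{thm:intro}
For every number field $F$ there is an isomorphism of $\Z[F^\times]$-modules
\[
H_3(\SL_2(F),\Z)_0\cong\bigoplus_{v\ \mathrm{finite}}\Z/(q_v+1)\{v\}.
\]
Hence, as an abelian group,
\[
H_3(\SL_2(F),\Z)\cong\Z^{r_2}\oplus\Z/w_2(F)\oplus\bigoplus_{v\ \mathrm{finite}}\Z/(q_v+1).
\]
\end{thm}

In particular, a class is determined by its images in $\kind$ and in the groups $H_3(\SL_2(F_v),\Z)$, and global units act trivially (Section \ref{sec:app}).

The main difficulty is at the prime $2$, where a module over the group of square classes is not detected by characters. The proof has three parts.
\begin{enumerate}
\item We compute the kernel up to torsion of bounded exponent, and exactly at odd primes. Approximation replaces the Euclidean algorithm.
\item We show that a power of the augmentation ideal annihilates the kernel modulo $2$. This makes Nakayama's lemma available, although the module is not finitely generated.
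\item We compute the coinvariants modulo $2$ from the homology of $\GL_2(F)$ in degrees $3$ and $4$, using \'etale Chern classes and Hilbert reciprocity.
\end{enumerate}

\begin{rem}
Part (1) builds on Hutchinson's character method and on the invariance property in \cite[Lemma 5.4]{HQ}. Cuitun Coronado \cite{Cor} observed that this property yields translations by $\ell\Z[\ell]$. The way we extract a valuation from it is in the spirit of the theory of rigid elements \cite{AEJ}. The proof of Lemma \ref{lem:torus} is related to the study of overgroups of nonsplit tori by Borevich and Koibaev. Residue maps coming from the tree are used in \cite{HMM}, and the combination of (2) and (3) is modelled on Stallings' theorem \cite{Sta}.
\end{rem}

\begin{rem}
We do not treat function fields. The proof uses the existence of a dyadic place in several ways.
\end{rem}

\subsection{Layout of the article}
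Section \ref{sec:rsc} recalls the known results that we need, and Section \ref{sec:arith} collects some arithmetic lemmas. In Section \ref{sec:res} we define the residue maps and state the main theorem precisely. Sections \ref{sec:bdd}, \ref{sec:nil} and \ref{sec:gl} correspond to the three parts above. The proof is completed in Section \ref{sec:main}, and Section \ref{sec:app} gives consequences.

\subsection{Notation}
Throughout, $F$ is a number field and
\[
G=\SL_2(F),\quad \tG=\GL_2(F),\quad H=H_3(G,\Z),\quad H_0=\ker(H\to\kind).
\]
The diagonal and monomial subgroups of $\tG$ are $T$ and $\mathcal N$.

Put $V=F^\times/(F^\times)^2$ and $V_v=F_v^\times/(F_v^\times)^2$. The image in $V_v$ of a subgroup $W\subset V$ is $W_v$. For a finite set $S$ of places, $V^S$ consists of the classes trivial in $V_v$ for all $v\in S$. The totally positive classes form $V^+$. A finite place is \emph{odd} if it does not divide $2$. The dimension of $V_v$ is $1$, $2$ or at least $3$ according as $v$ is real, odd or dyadic. We fix a dyadic place $v_0$.

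Let $R=\Z[V]$, with augmentation ideal $\I$. The class of $a$ is $\an a$, and $\pf a=\an a-1$, $\e=\an{-1}$. Note that $2\I\subset\I^2$. For a finite place $v$, put $\chi_v(a)=(-1)^{v(a)}$. If $\chi$ is a character of a subgroup of $V$, then $A_\chi$ is the largest quotient of the $R$-module $A$ on which that subgroup acts by $\chi$.

We call $A$ \emph{bounded} if a positive integer annihilates it, and \emph{nil} if $\I^nA\subset2A$ for some $n$. Quotients and extensions of nil modules are nil. A submodule $A'$ of a nil module $A$ is nil if $V$ acts trivially on $A/A'$. If an element $m$ is fixed by a subgroup of index $2^r$ in $V$, then $\I^{r+1}m\subset 2Rm$.

Put $k_2=K_2(F)/2$, with symbols $\{a,b\}$, and $N(a)=\{b\in V:\{a,b\}=0\}$. The Hilbert symbols $(a,b)_v\in\F$ identify $k_2$ with the finitely supported families $(z_v)$, indexed by noncomplex places, with $\sum z_v=0$. Those with no real component form $k_2^+$.

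\section{Refined scissors congruence groups}\label{sec:rsc}

\subsection{Results from $K$-theory}\label{sub:k}
We use the following facts.

(K1) $H_0$ is the kernel of $H\to H_3(\SL_3(F),\Z)$, and it is a direct summand of the abelian group $H$ \cite[Section 1 and Remark 2.1]{HQ}. The element of order $2$ in $\kind$ is the image of the generator of $H_3(\mu_2,\Z)$ \cite{Sus}.

(K2) Let $J\subset R$ be the ideal generated by the elements $\pf x\pf{1-x}$. Then $R/J=GW(F)$ and $R/(J,1+\e)=W(F)$. The third power of the fundamental ideal is $I^3=2I^2$. It is free abelian on elements $\rho_v$, for $v$ real, where $\rho_v$ has signature $8$ at $v$ and $0$ elsewhere; thus $\sum\rho_v=8$. Moreover $H_2(G,\Z)=I^2\times_{k_2}K_2(F)$ \cite{SusT}. It follows that $H_2(G,\F)=k_2$, and that the torsion subgroup of $H_2(G,\Z)$ is the kernel of the real symbols on $K_2(F)$.

(K3) $H_2(\tG,\Z)$ and $H_3(\GL_3(F),\Z)$ are stable. There is a map from $H_3(\GL_3(F),\Z)$ to the Bloch group $\mathcal B(F)$ whose restriction to $H_3(\tG,\Z)$ is onto, with kernel the image of $H_3(\mathcal N,\Z)$ \cite[Theorem 2.1, Proposition 3.1]{Sus}.

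(K4) Every element of the kernel of $H_3(\tG,\Z)\to H_3(\GL_3(F),\Z)$ is a sum of Pontryagin products of three elements of $T$ \cite[Theorem 3.1]{Mir}.

\subsection{The module $M$}
The $R$-module $\RP(F)$ has generators $[x]$, $x\in F^\times$, and relations $[1]=0$ and
\begin{equation}\label{five}
[x]-[hx]+\an x[h]-\an{x(1-x)}[hw]+\an{1-x}[w]=0,\qquad w=\frac{1-x}{1-hx},
\end{equation}
for $x,hx\neq1$. Its coinvariants form the scissors congruence group $\mathcal P(F)$. The kernel of $\lambda:[x]\mapsto\pf x\pf{1-x}\in R$ is $\RP_1(F)$. It contains the refined Bloch group $\mathcal{RB}(F)$, and $V$ acts trivially on the quotient.

We recall some identities from \cite[Section 3]{HR} and \cite[Proposition 2.7]{HQ}. The map $\psi(x)=[x]+\e[x^{-1}]$ is a $1$-cocycle on $F^\times$, and
\[
\lambda\psi(x)=-(1+\e)\pf x,\qquad\psi(x^2)\in R\psi(-1),\qquad\I^2\psi(-1)=0.
\]
The element $C=[x]+\e[1-x]+\pf{1-x}\psi(x)$ is independent of $x$ and lies in $\mathcal{RB}(F)$. It satisfies $3C=\psi(-1)$ and $6C=0$.

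Let $M$ be the quotient of $\RP(F)$ by the submodule generated by $C$ and all $\psi(x)$. Put $[0]=[\infty]=0$ in $M$. By \cite[Corollary 2.8]{HQ}, in $M$ we have
\begin{equation}\label{sym}
[x^{-1}]=[1-x]=-\e[x],\qquad\an x[x]=\an{1-x}[x]=\e[x].
\end{equation}
Define
\[
M_\pm=M/(1\mp\e)M,\qquad R_-=R/(1+\e),\qquad Z=\ker(\lambda:M\to R_-),
\]
and $Z_-=Z/(1+\e)M=\ker(M_-\to R_-)$.

\begin{prop}\label{prop:comp}
There is an $R$-linear map $H\to Z$ whose kernel is bounded and nil and whose cokernel has trivial action. It sends $H_0$ into $\I M$.
\end{prop}

\begin{proof}
By \cite[Theorem 4.3]{HB} there is a surjection $H\to\mathcal{RB}(F)$ with bounded kernel. The spectral sequence used there filters this kernel by subquotients of $H_3(F^\times,\Z)$ and $H_2(F^\times,\Z)$, with trivial action, and of $GW(F)\otimes\mu_2$. By (K2), a power of $\I$ annihilates the kernel. The composite $H\to\mathcal P(F)$ factors through $\kind$, so $H_0$ maps into $\I\RP(F)$.

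Since $(1+\e)R\cap\I=(1+\e)\I$, the map $\RP_1(F)\to Z$ is onto. Modulo $R\psi(-1)$, the cocycle $\psi$ defines an $R$-linear map on $\I/R\pf{-1}$, onto the span of the $\psi(x)$. Its composite with $\lambda$ is multiplication by $-(1+\e)$, which is injective on $\I/R\pf{-1}$. So the kernel of $\RP_1(F)\to Z$ is $RC$, which is bounded and nil.
\end{proof}

\section{Some arithmetic lemmas}\label{sec:arith}

\begin{lem}\label{lem:cft}
Let $W\subset V$ be a finite subgroup.
\begin{enumerate}
\item Let $c_v\in V_v$, with $c_v\in W_v$ for almost all $v$. If $\sum_v(c_v,b)_v=0$ for all $b\in V$, then $(c_v)$ is the image of an element of $W$.
\item Let $b_v\in V_v$ be trivial for almost all $v$, with $\sum_v(a,b_v)_v=0$ for all $a\in W$. Then some $b\in V$ satisfies $(a,b)_v=(a,b_v)_v$ for all $a\in W$ and all $v$.
\item If $z\in k_2$ and $a$ is a nonsquare wherever $z_v\neq0$, then $z=\{a,b\}$ for some $b$.
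\end{enumerate}
\end{lem}

\begin{proof}
By class field theory $V$ is its own annihilator in the restricted product of the $V_v$. By Chebotarev's theorem a class lying in almost every $W_v$ lies in $W$. This proves (1). Statement (2) is its dual, and (3) is a special case of (2).
\end{proof}

\begin{lem}\label{lem:index}
Let $W_1,\dots,W_n$ be subgroups of a finite group $W\subset V$, and let $S_1,\dots,S_n$ be finite sets of places. Put $V_i=V^{S_i}\cap\bigcap_{a\in W_i}N(a)$. Let $W'_{i,v}$ be $V_v$ if $v\in S_i$, and $(W_i)_v$ otherwise. Then
\[
[V:V_1\cdots V_n]\leq|W|^n\prod_v\Bigl|\bigcap_iW'_{i,v}\Bigr|.
\]
\end{lem}

\begin{proof}
$V_i$ is the kernel of $V\to\bigoplus_v\mathrm{Hom}(W'_{i,v},\F)$. So a character trivial on every $V_i$ is represented, for each $i$, by a family $c_i\in\prod_vW'_{i,v}$. By Lemma \ref{lem:cft}(1) the quotients $c_i/c_1$ lie in $W$. Once they are fixed, $c_1$ is determined modulo $\prod_v\bigcap_iW'_{i,v}$.
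\end{proof}

A \emph{period} of a function $f$ on $F$ is an element $\tau$ with $f(x+\tau)=f(x)$ for all $x$.

\begin{lem}\label{lem:per}
Let $f$ have a nonzero period. Let $E\subset F^\times$ generate the field $F$, and suppose that for each $\mu\in E$ the function $f$ is invariant under some map $x\mapsto\mu x+\nu$. Let $\Omega$ be the set of finite places at which all elements of $E$ are units. Then there is a finite set $S\subset\Omega$ such that every element which is sufficiently small at $S$ and integral on $\Omega\setminus S$ is a period.

The values of a nonconstant rational function on a cofinite subset of $F$ generate the field $F$.
\end{lem}

\begin{proof}
The periods form a module over the ring $\Lambda$ generated by $E$ and its inverses. Since $\Q\Lambda=F$, we have $n\mathcal O_F\subset\Lambda$ for some $n>0$, and so $n\Lambda\mathcal O_F\subset\Lambda$. The overring $\Lambda\mathcal O_F$ of the Dedekind domain $\mathcal O_F$ is the ring of elements integral on $\Omega$. Thus the periods contain a nonzero ideal of that ring.

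If the values of a rational function lay in a proper subfield, two distinct complex embeddings $\sigma,\sigma'$ would agree on them. The points $(\sigma u,\sigma'u)$, $u\in F$, are Zariski dense in the plane, so the function would be constant.
\end{proof}

The complement of a proper subspace spans a vector space. Applying this one variable at a time gives the following \emph{spanning principle}: if $\dim V_v\geq n$, then an $n$-linear map on $V$ vanishes provided it vanishes on all tuples which are independent in $V_v$.

\section{Residue homomorphisms}\label{sec:res}

For each finite place $v$, with residue field $k$ of order $q=q_v$, Hutchinson defines an $R$-linear map
\[
\bar S_v:H\to\mathcal P(k)\half\{v\}.
\]
The target is cyclic of order the odd part of $q+1$ \cite[Corollary 2.3 and Section 4]{HQ}. We need a different map at the prime $2$.

Let $v$ be odd, with valuation ring $\mathcal O_v\subset F$ and uniformizer $\pi$. Until the end of the proof of Lemma \ref{lem:res}, homology has coefficients in $\Z_{(2)}$. Let $D$ be the diagonal subgroup of $\SL_2(k)$. Its inclusion in either triangular subgroup is a homology isomorphism. By the calculations in \cite[Section 3]{HB},
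\[
H_2(\SL_2(k),D)=k^\times\otimes\Z_{(2)},\qquad P_v:=H_3(\SL_2(k),D)=H_3(\SL_2(k))/H_3(D).
\]
The group $P_v$ is cyclic of order the $2$-part of $q+1$. Also $H_3(\SL_2(k))$ injects into $H_3(\GL_2(k))$, so $\GL_2(k)$ acts trivially on $P_v$.

We have $G=G_0*_\Gamma G_1$, where $G_0=\SL_2(\mathcal O_v)$, $G_1$ is its conjugate by $\diag(\pi,1)$, and $\Gamma=G_0\cap G_1$ \cite{Ser}. Hence $H_n(G,\Gamma)=H_n(G_0,\Gamma)\oplus H_n(G_1,\Gamma)$. Reducing the two summands gives two maps
\[
\partial'_v,\ \partial_v:H_n(G)\to H_n(\SL_2(k),D).
\]
They factor through $H_n(\SL_2(F_v))$, and are defined equally with $\F$-coefficients. As $\partial_v$ kills $H_n(G_0)$, each class is killed by almost all $\partial_v$. We obtain
\[
\partial:H\otimes\Z_{(2)}\to\bigoplus_{v\ \mathrm{odd}}P_v.
\]

\begin{lem}\label{lem:res}
\begin{enumerate}
\item If $v(a)$ is even, then $\partial_v\an a=\partial_v$ on $H$. If $v(a)$ is odd, then $\partial_v\an a=-\partial_v$ on $H_0$.
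\item On $H_2(G)$, the map $\partial_v$ is the tame symbol, up to an automorphism of the target.
\item Every element of order $2$ in $\bigoplus P_v$ is the image of an element of order $2$ in $H_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For a unit $u$, conjugation by $\diag(1,u)$ preserves the amalgam. Conjugation by $\sigma_\pi=\left(\begin{smallmatrix}0&\pi\\1&0\end{smallmatrix}\right)$ exchanges the factors. So $\partial_v\an a$ is $\partial_v$ or $\partial'_v$, according to the parity of $v(a)$. We must show that $\partial_v+\partial_v'$ kills $H_0$.

The group $\tG$ is the amalgam of $\pi^\Z\GL_2(\mathcal O_v)$ and $\Gamma'\rtimes\sigma_\pi^\Z$ over $\pi^\Z\Gamma'$, where $\Gamma'$ is the Iwahori subgroup. Reduce modulo $\pi$, sending the scalar $\pi$ to $1$ and $\sigma_\pi$ to $\sigma_1$. This maps $B\tG$ to the double mapping cylinder of
\[
B\GL_2(k)\longleftarrow B(\text{triangular subgroup})\longrightarrow B\mathcal N(k),
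\]
where the right-hand map is projection to the diagonal. Replacing the triangular subgroup by $T(k)$ does not change the homology, and the resulting space maps to $B\GL_2(k)$. We get a map $\tau:H_3(\tG)\to H_3(\GL_2(k))$.

Restricting the amalgam to the standard apartment shows that on $\mathcal N$ the map $\tau$ is induced by the homomorphism $\mathcal N\to\mathcal N(k)$ which sends $\pi$ to $1$. Since $\Lambda^3T(k)=0$, (K1) and (K4) give $\tau(H_0)=0$. On $G$, the map $\tau$ is induced by folding the two copies of $B\SL_2(k)$, glued along $BD$, onto one. So it lands in $H_3(\SL_2(k))$, and its image in $P_v$ is $\partial_v+\partial'_v$.

(2) The groups $H_1(G_i)$ vanish $2$-locally. Hence $H_2(G)\to H_2(G,G_0)=H_2(G_1,\Gamma)\to H_1(\Gamma)$ is onto, and so is $\partial_v$. It is pulled back from an amalgam of finite groups, so it classifies a topological central extension of $\SL_2(F_v)$. By Moore's theorem \cite{Moo} it factors through the tame symbol.

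(3) Multiplication by the central element $-1$ gives maps $\theta:H_2\to H_3$ with $2\theta=0$, and these commute with $\partial_v$. We claim that $\theta$ is nonzero on $H_2(\SL_2(k),D)$.

Put $\bar G=\mathrm{PSL}_2(k)$ and $\bar D=D/\pm1$. The mod $2$ Betti numbers of $\bar G$ in degrees $0$ to $4$ are $1,0,1,2,1$ \cite{FP}, so $H_4(\bar G)=0$. The second Chern class of the Brauer lift of the adjoint representation restricts to a generator of $H^4(\bar D,\Z)$, so $H_3(\bar D)$ injects into $H_3(\bar G)$. Therefore $H_4(\bar G,\bar D)=0$. Consider the spectral sequence of the pair $(\SL_2(k),D)$ over $(\bar G,\bar D)$. Its columns $0$ and $1$ vanish, and so does $E^2_{4,0}$. Thus $E^2_{2,1}=k^\times/(k^\times)^2$ injects into $P_v$. This subgroup is the image of $\theta$, which proves the claim.

The tame symbols map $H_2(G)$ onto $\bigoplus_{v\text{ odd}}k(v)^\times/2$, since reciprocity can be satisfied at $v_0$. By (2), $\partial\theta$ is onto the $2$-torsion of $\bigoplus P_v$. Finally, by (K1) we can move $\theta(z)$ into $H_0$ by adding a class from $H_3(\mu_2)$, and $\partial$ kills that class.
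\end{proof}

Our main theorem is the following precise form of Theorem \ref{thm:intro}.

\begin{thm}\label{thm:main}
The maps
\[
\bar S:H_0\half\to\bigoplus_{v\ \mathrm{finite}}\mathcal P(k(v))\half\{v\},\qquad
\partial:H_0\otimes\Z_{(2)}\to\bigoplus_{v\ \mathrm{odd}}P_v\{v\}
\]
are isomorphisms of $R$-modules.
\end{thm}

\section{The homology up to bounded torsion}\label{sec:bdd}

\subsection{One character at a time}

\begin{lem}\label{lem:char}
Let $\chi\neq1$ be a character of $V$ with $\chi(-1)=1$. Let $f$ be a function from $\mathbb P^1(F)$ to an abelian group such that $f(1)=0$, $f(x^{-1})=-f(x)$, and $f(x)+f(1-x)$ is constant. Suppose that $f(hx)=f(x)$ for all $x$ whenever $\chi(h)=1$ and $\chi(1-h)=-1$. Then either $f=0$, or $\chi=\chi_v$ for some $v$ and $f$ factors through $\mathbb P^1(k(v))$.
\end{lem}

\begin{proof}
Let $\mathcal L=\{\ell:\chi(\ell)=-1,\ \chi(1-\ell)=1\}$. For $h=1-\ell$, the function $f$ is invariant under $x\mapsto hx$ and $x\mapsto1-h(1-x)$. So each $\ell\in\mathcal L$ is a period. If $\chi(y)=-1$, then exactly one of $y,y^{-1}$ lies in $\mathcal L$. Thus $E=1-\mathcal L$ generates $F$, and Lemma \ref{lem:per} applies.

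Let $v\in\Omega$, with maximal ideal $\mathfrak m_v$. If $y\in1+\mathfrak m_v$, then neither $1-y$ nor $1-y^{-1}$ is a unit, so $\chi(y)=1$. By approximation a nontrivial character cannot have this property at two places. So $|\Omega|\leq1$. If $\Omega$ is empty, every element of $F$ is a period and $f=0$.

Let $\Omega=\{v\}$. If $\chi$ is trivial on units, then $\chi=\chi_v$ and $\mathcal L$ contains all uniformizers. These span $\mathfrak m_v$, so $f$ factors through $\mathbb P^1(k(v))$. Otherwise $\mathcal L$ contains a unit $u$, and with it $u+\mathfrak m_v$. The ring generated by $E$ maps onto $k(v)$, since its image contains every class on which $\chi=-1$. So all of $\mathcal O_v$ consists of periods, and $f=0$.
\end{proof}

\begin{prop}\label{prop:odd}
The map $\bar S$ of Theorem \ref{thm:main} is an isomorphism.
\end{prop}

\begin{proof}
Let $\RP_+(F)$ be the quotient of $\RP(F)$ by the $\psi(x)$ and the image of $1-\e$. By \cite[Theorem 2.6]{HQ}, $H_0\half=\I H\half\cong\I\RP_+(F)\half$. In particular $\bar S$ lands in the direct sum. By \cite[Proposition 2.9]{HQ} it is enough to check each $\chi$-component. Both sides vanish if $\chi=1$ or $\chi(-1)=-1$. The case $\chi=\chi_v$ is \cite[Theorem 3.7]{HQ}.

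For any other $\chi$ the target vanishes. The function $x\mapsto[x]$, with values in $\RP_+(F)\half_\chi$ and with $[0]=-[\infty]=C$, satisfies the hypotheses of Lemma \ref{lem:char} by \cite[Lemma 5.4]{HQ}. So the source vanishes too.
\end{proof}

\subsection{A uniform bound}
We now repeat this argument with control of the denominators.

\begin{lem}\label{lem:key}
Let $x,h,hx\neq0,1$. Let $\chi$ be a character of a subgroup of $V$ containing $x$, $1-x$, $h$, $1-h$ and $1-hx$. If $\chi(h)=1$ and $\chi(1-h)=-1$, then $2[x]=2[hx]$ in $(M_+)_\chi$.
\end{lem}

\begin{proof}
By \eqref{sym}, for each of the five arguments $y$ in \eqref{five} we have $2[y]=0$ unless $\chi(y)=\chi(1-y)=1$. In particular $2[h]=0$. If $\chi(x)=-1$, or if $\chi(1-x)=\chi(1-hx)=-1$, both sides vanish. Otherwise either $\chi(w)=\chi(hw)=-1$, or $\chi$ takes the value $-1$ on both
\[
1-w=\frac{x(1-h)}{1-hx}\quad\text{and}\quad1-hw=\frac{1-h}{1-hx}.
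\]
Then $2[w]=2[hw]=0$, and \eqref{five} gives the result.
\end{proof}

\begin{cor}\label{cor:char}
Let $\chi\neq1$ be a character of $V$. Then $2(M_+)_\chi=0$ unless $\chi=\chi_v$ for some $v$. In that case its order divides $q_v+1$.
\end{cor}

\begin{proof}
We may assume $\chi(-1)=1$. Apply Lemma \ref{lem:char} to $f(x)=2[x]$. If $\chi=\chi_v$ and $q_v\geq4$, the five-term relations over $k(v)$ lift to $F$. So $2(M_+)_\chi$ is a quotient of $\mathcal P(k(v))$, whose order divides $q_v+1$ by \cite[Lemma 2.2]{HQ}. If $q_v=2$ the group is zero. If $q_v=3$ it is generated by $f(-1)=-f(-1)$.
\end{proof}

\begin{lem}\label{lem:cont}
For each nonsquare $a$ there is a finite set $S(a)$ of finite places, at each of which $a$ is a nonsquare, such that $V^{S(a)}$ acts trivially on $32\pf aM_+$.
\end{lem}

\begin{proof}
Put $f(x)=32\pf a[x]$ and $h=\bigl(\frac{1-au^2}{1+au^2}\bigr)^2$. Then $h$ is a square and $\an{1-h}=\an a$. For fixed $x$, the classes in Lemma \ref{lem:key} generate a group $V_0$ of order dividing $16$. The elements $e_\chi=\sum_{g\in V_0}\chi(g)g$ have sum $|V_0|$, and $e_\chi\pf a=0$ when $\chi(a)=1$. So Lemma \ref{lem:key} gives $f(hx)=f(x)$; the excluded values of $x$ are covered by \eqref{sym}.

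As in Lemma \ref{lem:char}, $1-h$ is a period. At a place where $a$ is a square, $h$ takes arbitrarily small values. Lemma \ref{lem:per} therefore provides a set $S=S(a)$ of the required kind.

Fix $x\neq0,1$, and let $b\in V$ be trivial at $S$ and at the poles of $x$. Represent $b$ by an algebraic integer very close to $1$ at these places. Then $x(b-1)$ is a period, so $f(bx)=f(x)$. By \eqref{sym} this element is fixed by $\an x$ and $\an{bx}$, hence by $\an b$. Since $f(x^{-1})=-f(x)$, the same holds with zeros in place of poles. The two subgroups so obtained generate $V^S$.
\end{proof}

\begin{lem}\label{lem:minus}
$Z_-$ is bounded.
\end{lem}

\begin{proof}
In $M_-$, both $\an x$ and $\an{1-x}$ act as $-1$ on $[x]$. Write $\lambda(x)$ for $\lambda([x])$. Multiply \eqref{five}, with $y=hx$, by $2\lambda(x)\lambda(y)$. On the image of this operator $\an h$, $\an w$ and $\an{hw}$ act as $+1$, so the last three terms vanish. We obtain $8\lambda(y)[x]=8\lambda(x)[y]$. Hence $8JZ_-=0$, and $8Z_-$ is a $W(F)$-module.

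By (K2) it suffices to bound $8\rho_vZ_-$ for $v$ real. This is a quotient of $(Z_-)_\chi$, where $\chi$ is the sign at $v$. Now $2(M_-)_\chi=0$, because $x$ or $1-x$ is positive at $v$. The kernel of $(Z_-)_\chi\to(M_-)_\chi$ is a quotient of $H_1(V,\lambda(M)\otimes\chi)$, which lies in an exact sequence
\[
H_2(V,W(F)\otimes\chi)\to H_1(V,\lambda(M)\otimes\chi)\to H_1(V,R_-\otimes\chi).
\]
The homology of $V$ in positive degrees, with coefficients in $\Z$ twisted by any character, is killed by $2$. So the left-hand term is bounded by (K2), and the right-hand term by Shapiro's lemma.
\end{proof}

\begin{prop}\label{prop:bdd}
There are an integer $n>0$ and submodules $N_v\subset H_0$, one for each finite place, such that $V$ acts on $N_v$ by $\chi_v$, the order of $N_v$ divides $q_v+1$, and $nH_0\subset\sum_vN_v$.
\end{prop}

\begin{proof}
We first prove the analogue for $\I^2M_+$. By approximation, $\I^2$ is generated by products $\pf a\pf b$ in which $b$ is a nonsquare at no more than one place of $S(a)$. Then $|S(a)\cap S(b)|\leq1$. By Lemma \ref{lem:cont}, $V$ acts on $32\pf a\pf bM_+$ through $V_v$, for a single finite place $v$.

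Choose a complement $V_0$ to $V^{\{v\}}$. The operators $\rho=32e_\chi\pf a\pf b$, for the characters $\chi$ of $V_v\cong V_0$, have sum $32|V_v|\pf a\pf b$. The group $V$ acts on $\rho M_+$ by $\chi$, so $\rho M_+$ is a quotient of $(M_+)_\chi$. If $\chi(a)=1$ or $\chi(b)=1$, it is killed by $2$. Otherwise, by Corollary \ref{cor:char}, it is killed by $2$ unless $\chi=\chi_v$.

Two of the remaining operators $\rho,\rho'$ belonging to the same $v$ satisfy
\[
128|V_v|\rho=\rho\rho'=128|V_v|\rho'\quad\text{on }M_+.
\]
Fix one of them, if there is one, and put $N'_v=2\rho M_+$; otherwise put $N'_v=0$. The order of $N'_v$ divides $q_v+1$. Since $|V_v|$ is bounded, $n_0\I^2M_+\subset\sum N'_v$ for some $n_0>0$.

Now consider $\iota:H\to Z\to M_+$. If $z\in Z$ dies in $M_+$, then $2z=(1-\e)z$, and $(1-\e)Z$ is a quotient of $Z_-$. By Lemma \ref{lem:minus} and Proposition \ref{prop:comp}, some $n_1>0$ kills $\ker\iota$. Since $(1+\e)M\subset Z$, the same proposition gives
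\[
N_v'\subset2\I^2M_+\subset\iota(H_0)\subset\I M_+.
\]
Take $N_v=n_1(H_0\cap\iota^{-1}N'_v)$, which is a quotient of $N'_v$, and $n=2n_0n_1$.
\end{proof}

\section{Nilpotence modulo $2$}\label{sec:nil}

\begin{lem}\label{lem:torus}
Let $h\neq0,1$, and let $m$ be an element of an $R$-module. Suppose that $\an hm=m$ and
\begin{equation}\label{tor}
\pf x\pf{(1-x)(1-hx)}m=0\quad\text{for all }x\neq0,1,h^{-1}.
\end{equation}
Then $\I^nm\subset2Rm$, with $n$ depending only on $F$.
\end{lem}

\begin{proof}
Let $a\in F^\times$ with $\pf am\neq0$. Then $a$ and $a'=ah$ are nonsquares. Let $V'\subset V$ be the stabilizer of $\pf am$. We first show:

$(*)$ \emph{There is a finite set $S$ of finite places, at each of which $a$ is a nonsquare, such that $V'$ contains a subgroup of index at most $2$ in $N(a)\cap V^S$.}

Define $f:\mathbb P^1(F)\to V/V'$ by $f(y)=y^2-a$ and $f(\infty)=1$. By \eqref{tor}, with $x=a/y^2$, we also have $f(y)=y^2-a'$. So $f$ is a homomorphism for both of the group laws
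\[
y\oplus t=\frac{yt+a}{y+t},\qquad y\oplus't=\frac{yt+a'}{y+t}.
\]
It is therefore invariant under
\[
y\mapsto(y\oplus t)\oplus'(-t)=\frac{t^2-a'}{t^2-a}\,y+\frac{t(a-a')}{t^2-a}.
\]
Comparing $t$ with $-t$ gives a nonzero period. The multiplier is unbounded at every place where $a$ is a square. Take $S$ from Lemma \ref{lem:per}, and enlarge it by the finite places at which $a$ is a nonsquare and $2a$ is not a unit. Let $P$ be the set of the other finite places at which $a$ is a nonsquare. Any element small at $S$ and integral on $P$ is a period.

Put $L=F(\sqrt a)$, and let $U$ be a small open subgroup of $\prod_{v\in S}L_v^\times$. By weak approximation in $F$ and in the norm one torus, each class in $N(a)\cap V^S$ is the norm of some $\ell=\alpha+\beta\sqrt a\in U\cap L^\times$. The places of $P$ are inert, so $d(\ell)=\sum_{v\in P}\min(v(\alpha),v(\beta))$ is a homomorphism. It suffices to prove that $f(\alpha/\beta)=1$ when $d(\ell)$ is even and $\beta\neq0$.

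Let $P'=\{v\in P:v(\alpha)<v(\beta)\}$. By Dirichlet's theorem for ray classes there is a totally positive $\alpha'$, very close to $\alpha$ at $S\cup P'$, such that $v(\alpha')=v(\beta)$ at all other finite places but one, $w$, where $w(\alpha')=w(\beta)+1$. As $\alpha'$ is a square at $S$, reciprocity for $\{\alpha',a\}$ shows that $\sum_{v\in P}v(\alpha')$ is even. This sum would be $d(\ell)+1$ if $w\in P$, so $w\notin P$. Hence $(\alpha'-\alpha)/\beta$ and $a\beta/\alpha'$ are periods. Since $a/y=y\oplus0$, we get
\[
f(\alpha/\beta)=f(\alpha'/\beta)=f(a\beta/\alpha')f(0)=f(0)^2=1.
\]
This proves $(*)$.

The group $V$ is generated by classes with odd valuation at a bounded number of places: invert finitely many primes to get a principal ideal domain, and take its units and prime elements. Let $a_1,a_2$ be two such generators. Modulo $2Rm$, the element $m'=\pf{a_1}\pf{a_2}m$ is a multiple of $\pf am$ for each of $a=a_1,a_2,a_1a_2$. So it is zero, or it is fixed by the three subgroups given by $(*)$. Apply Lemma \ref{lem:index}. The intersection at $v$ is trivial if one of the three classes is a square at $v$. This fails only if $v$ is dyadic or some $v(a_i)$ is odd. So the stabilizer of $m'$ modulo $2Rm$ has index bounded in terms of $F$, and the lemma follows.
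\end{proof}

\begin{prop}\label{prop:nil}
$H$ and $H_0$ are nil.
\end{prop}

\begin{proof}
By Proposition \ref{prop:comp} it suffices to show that $Z$ is nil.

Multiply \eqref{five} by $\pf{-x}\pf{-w}(1+\an h)$. By \eqref{sym}, this kills all terms but the third. So $m=(1+\e)[h]$ satisfies the hypotheses of Lemma \ref{lem:torus}, and $(1+\e)M$ is nil.

It remains to treat $Z_-$. Put $\bar M=M_-/2$ and $\bar Z=\ker(\bar M\to R_-/2)$. Then $Z_-/2$ embeds in $\bar Z$: either $R_-$ is torsion-free, or $\e=1$ and $Z_-=\bar Z$. We show that a power of $\I$ kills $\bar Z$.

Let $M'\subset\bar Z$ be generated by the $[h]$ with $\pm h$ a square. Multiplying \eqref{five} by $\pf x\pf w$ shows that these generators satisfy the hypotheses of Lemma \ref{lem:torus}. So $M'$ is nil, and we may work in $\bar M/M'$. There $[x]=[1-x]=[x^{-1}]$. Multiplying \eqref{five} by $\pf w$ gives
\begin{equation}\label{link}
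\pf{1-y}[x]=\pf{1-x}[y]\quad\text{whenever }\pm y/x\text{ is a square}.
\end{equation}

For arbitrary $x,y\neq0,1$, put $p(x,y)=\lambda(y)[x]+\lambda(x)[y]$. Choose signs, and let $b\in N(\pm x)\cap N(\pm y)$. There are $x',y'$ in the square classes of $\pm x,\pm y$ with $1-x'$ and $1-y'$ in the class of $b$. By \eqref{link},
\[
\pf b[x]=\pf{1-x}[x'],\qquad\pf b[y]=\pf{1-y}[y'],\qquad\pf y[x']=\pf x[y'];
\]
for the last equality we applied it to $1-x'$ and $1-y'$. It follows that $\pf bp(x,y)=0$.

By symmetry, $p(x,y)$ is fixed by $N(x_1)\cap N(y_1)$ for every $x_1$ in the set $\{\pm x,\pm(1-x),\pm x(1-x)\}$ and every $y_1$ in the corresponding set for $y$. In any quotient of $V$, the six subgroups generated by the $x_1$ have trivial intersection. Applying this twice, the $36$ subgroups generated by the pairs $x_1,y_1$ have trivial intersection in every $V_v$. By Lemma \ref{lem:index}, the stabilizers of the $p(x,y)$ have bounded index. So these elements generate a nil submodule $\Pi$.

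Finally, for $z\in\bar Z$ we have $\lambda(y)z\equiv\lambda(z)[y]=0$ modulo $M'$ and $\Pi$. The remaining quotient of $\bar Z$ is thus a $W(F)/2$-module, and $\I^3$ kills it by (K2).
\end{proof}

\section{The mod $2$ homology of $\GL_2$}\label{sec:gl}

In this section homology has coefficients in $\F$ unless otherwise indicated. We write $V$ additively; $\e$ is the class of $-1$.

\subsection{Chern classes}
A representation of a group $\Gamma$ over $F$ has \'etale Chern classes $c_i\in H^{2i}(B\Gamma\times\operatorname{Spec}F,\F)$ \cite{Gro}. Their K\"unneth components are maps $H_j(\Gamma)\to H^{2i-j}(F,\F)$. We denote the components of $c_2$ by
\[
\omega:H_2(\Gamma)\to k_2,\qquad\kappa:H_3(\Gamma)\to V,\qquad\nu:H_4(\Gamma)\to\F.
\]
For $\Gamma=\GL_n(F)$ they vanish on $\GL_1(F)$, and there are no other components. The map $\omega$ induces the identification $H_2(G)=k_2$.

Put $A_j=H_j(F^\times)$, and write Pontryagin products by juxtaposition. Then $A_1=V$ and $A_2=\Lambda^2V\oplus\F\xi$, where $\xi$ comes from $H_2(\mu_2)$. The coproduct of $\xi$ is $\xi\otimes1+\e\otimes\e+1\otimes\xi$. On $A_1$ the class $c_1$ is the identity. On $A_2$ it kills $\Lambda^2V$ and sends $\xi$ to $1$. Write $(x|y)$ for the cross product in $H_*(T)$; in $H_*(\tG)$ it equals $(y|x)$. The Whitney formula gives
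\begin{equation}\label{whit}
\omega(a|b)=\{a,b\},\qquad\kappa(a|bc)=0,\qquad\kappa(a|\xi)=a.
\end{equation}
If $x\in H_n(\tG)$ has coproduct $\sum x'\otimes x''$, put
\[
\tilde\omega(x)=\sum\det x'\otimes\omega(x'')\in A_{n-2}\otimes k_2,\qquad
\tilde\kappa(x)=\sum\det x'\otimes\kappa(x'')\in A_{n-3}\otimes V.
\]

Let $v$ be real, with sign $s_v:V\to\F$. Over $\mathbb R$ the class $c_2$ of a rank two bundle is $w_2(w_2+w_1\e+\e^2)$, in terms of Stiefel--Whitney classes. Hence
\begin{equation}\label{real}
s_v\circ\kappa=(s_v\circ\det)\cup\omega_v\quad\text{in }H^3(\tG).
\end{equation}

Put $\bar H=H_3(G)$ and $\bar H_0=H_0/2\subset\bar H$.

\begin{lem}\label{lem:stable}
The map $\kappa:H_3(\SL(F))\to V$ is bijective, and there is an exact sequence $0\to\bar H_0\to\bar H\xrightarrow{\kappa}V^+\to0$.
\end{lem}

\begin{proof}
$H_3(\SL(F))$ is an extension of the $2$-torsion of $K_2(F)$ by $\kind/2$, and the latter has order $2^{r_2+1}$. Let $y_b$ be the image of $(b|\xi)$ under $(s,t)\mapsto\diag(s,t,s^{-1}t^{-1})$. Then $\kappa(y_b)=b$, and the Bockstein of $y_b$ is $\{-1,b\}\in K_2(F)$. By Tate \cite{Tat}, the map $b\mapsto\{-1,b\}$ sends $V$ onto the $2$-torsion of $K_2(F)$, with kernel of order $2^{r_2+1}$. So $b\mapsto y_b$ is bijective. The exact sequence now follows from (K1), (K2) and the universal coefficient theorem.
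\end{proof}

\subsection{Degree three}

\begin{lem}\label{lem:quad}
Let $W\subset V$ be a finite subspace. Let $Q:W\times V\to\F$ be a polynomial function of degree at most $2$ in the first variable and linear in the second, with $Q(a,b)=0$ whenever $\{a,b\}=0$. Then $Q(a,b)=\sum_v\ell_v(a)(a,b)_v$ for some affine functions $\ell_v$ on $W$.
\end{lem}

\begin{proof}
We begin with a remark. Let $x_1,\dots,x_r$ be part of a system of coordinates on $W$, and put $U_i=\{x_i=1\}$. An affine function on $\bigcap_{i\in I}U_i$ is uniquely a constant plus a combination of the $x_j+1$ with $j\notin I$. So the \v Cech complex of affine functions for the $U_i$ is a direct sum of cochain complexes of simplices. Every $1$-cocycle is therefore a coboundary, and every $0$-cocycle comes from an affine function on $W$.

For each $a$ we can write $Q(a,b)=\sum_v\Phi_v(a)(a,b)_v$. By reciprocity we may add the same function of $a$ to all the $\Phi_v$. For a pair $\alpha=(v,b_v)$ with $b_v\in V_v$, put $x_\alpha(a)=(a,b_v)_v$ and $\Phi_\alpha=\Phi_v$. Lemma \ref{lem:cft}(2) shows:

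$(**)$ \emph{If a finite sum $\sum x_\alpha$ vanishes on a subspace of $W$, then $\sum\Phi_\alpha x_\alpha$ has degree at most $2$ on that subspace.}

Choose pairs for which the $x_\alpha$ are coordinates $x_1,\dots,x_n$ on $W$. By $(**)$, $(\Phi_i+\Phi_j)x_i$ has degree at most $2$ on $\{x_i=x_j\}$. So $\Phi_i+\Phi_j$ is affine on $U_i\cap U_j$. By the remark, after adding a common function to all the $\Phi_v$, we may assume that $\Phi_i$ is affine on $U_i$ for every $i$.

Every $x_\alpha$ is a sum of some of the $x_i$. So $(**)$ now shows that $\Phi_\alpha x_\alpha$ has degree at most $2$, that is, $\Phi_\alpha$ is affine on $\{x_\alpha=1\}$. Apply the remark to coordinates on $W_v$. It gives an affine function $\ell_v$ equal to $\Phi_v$ outside the kernel of $W\to V_v$.
\end{proof}

\begin{prop}\label{prop:inj}
The map $(\det,\tilde\omega,\kappa):H_3(\tG)\to A_3\oplus(V\otimes k_2)\oplus V$ is injective.
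\end{prop}

\begin{proof}
Let $\zeta$ be in the kernel. The corresponding map for $\GL(F)$ is injective, by Lemma \ref{lem:stable} and the Hochschild--Serre spectral sequence. So $\zeta$ dies stably. By (K3) it is the reduction of an integral class which is stably divisible by $2$. After subtracting twice a class from $H_3(\tG,\Z)$, we may assume that this class dies in $\mathcal B(F)$, and hence comes from $\mathcal N$.

The mod $2$ homology of the wreath product $\mathcal N$ is spanned by that of $T$ and that of the subgroup generated by scalar and permutation matrices \cite[Section 3]{Qui}. The second subgroup is conjugate into $T$. Thus
\[
\zeta=(1|x)+\sum_i(a_i|b_ic_i)+(a|\xi).
\]
Here $a=\kappa(\zeta)=0$, and
\begin{equation}\label{syz}
0=\tilde\omega(\zeta)=\sum_i b_i\otimes\{a_i,c_i\}+c_i\otimes\{a_i,b_i\}.
\end{equation}
Let $\gamma\in H^3(\tG)$. We must show that $\gamma(\zeta)=0$. Subtracting a class pulled back by $\det$, we may assume that $\gamma$ vanishes on $\GL_1(F)$. Write $\gamma(a;b,c)$ for its value on $(a|bc)$. We establish two identities.

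For $y\in H_2(\tG)=A_2\oplus k_2$, let $a*y$ be its product with the scalar matrix $a$. The class $y=(b|c)+(1|bc)$ has components $(0,\{b,c\})$, and
\[
\gamma(a*y)=\gamma(a;b,c)+\gamma(b;c,a)+\gamma(c;a,b).
\]
This expression is alternating in $a,b,c$, and it depends only on $a$ and $\{b,c\}$. So it factors through $K_3^M(F)/2$. That group is spanned by the symbols $\{-1,-1,a\}$, on which an alternating form vanishes. Hence
\begin{equation}\label{jac}
\gamma(a;b,c)+\gamma(b;c,a)+\gamma(c;a,b)=0,\qquad\gamma(a*k_2)=0.
\end{equation}

Next let $a$ be a nonsquare with $\{a,b\}=0$. Embed $L^\times=F(\sqrt a)^\times$ in $\tG$, and let $\ell\in L^\times$ have norm $b$. Let $y\in H_2(L^\times)$ be the Pontryagin product of $\sqrt a$ and $\ell$. Then $a*y=0$, as $a$ is a square in $L$. In $H_2(\tG)$ we have $y\equiv(1|(a+\e)b)$ modulo $k_2$. By \eqref{jac}, the function
\[
Q(a,b):=\gamma(a;a+\e,b)
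\]
therefore vanishes whenever $\{a,b\}=0$.

Apply Lemma \ref{lem:quad}, with $W$ containing all the $b_i$ and $c_i$. Extend the linear part of $\ell_v$ to a linear form $\Phi_v$ on $V$. By \eqref{jac}, for $b,c\in W$ and $a\in V$,
\begin{align*}
\gamma(a;b,c)&=Q(b+c,a)+Q(b,a)+Q(c,a)\\
&=\sum_v\Phi_v(b)(a,c)_v+\Phi_v(c)(a,b)_v.
\end{align*}
Now \eqref{syz} gives $\gamma(\zeta)=0$.
\end{proof}

\subsection{Degree four}
We need one family of cycles in degree four which do not come from the torus.

\begin{lem}\label{lem:wu}
Let $\phi:k_2\to\F$ be linear. Suppose that $\phi$ kills the image of the component $H_4(\tG)\to k_2$ of $c_1c_2$. Then $\phi(k_2^+)=0$.
\end{lem}

\begin{proof}
For a line bundle, $Sq^1c_1=\e c_1$. By the splitting principle, in rank two we have $Sq^1c_2=0$ and $Sq^2c_2=c_1c_2+\e^2c_2$. Take components in $H^4(\tG)$. The first identity gives $Sq^1\kappa=0$. The second, with the hypothesis, then gives
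\begin{equation}\label{sq}
(\phi\omega)^2=\phi\{-1,-1\}\,\nu.
\end{equation}
By approximation and Lemma \ref{lem:cft}(3), every element of $k_2^+$ has the form $\{t,b\}$ with $b\in N(-1)$. Suppose that $\phi\{t,b\}=1$ for such a pair.

Let $\Sigma=S^1\times S^1$, mapped to $B\tG$ by $\diag(b,1)$ and $\diag(1,b)$. Its fundamental class dies in $H_2(\tG)$, since $\{b,b\}=0$. Let $Y$ be the mapping torus of the involution which exchanges the factors of $\Sigma$; it is doubly covered by $\Sigma\times S^1$. Let $X$ be the double mapping cylinder of
\[
Y\longleftarrow\Sigma\times S^1\longrightarrow B\tG\times S^1.
\]
The class $[\Sigma\times S^1]$ dies on both sides, so it is the Mayer--Vietoris boundary of some $[X]\in H_4(X)$.

Define $f_t:X\to B\tG$ to be the identity on $B\tG$, sending the last circle to the scalar $t$ and the base circle of $Y$ to $\sigma_t=\left(\begin{smallmatrix}0&t\\1&0\end{smallmatrix}\right)$. Over $\mathbb C$ these representations vary continuously with $t\in\mathbb C^\times$, so $f_t^*\nu=f_1^*\nu$. By \eqref{sq}, the class $y=f_t^*\phi\omega+f_1^*\phi\omega$ satisfies $y^2=0$. By the formula for $c_2$ of a tensor product with a line bundle, $y$ restricts to $\eta\times s$ on $B\tG\times S^1$. Here $\eta(g)=\phi\{t,\det g\}$ and $s$ generates $H^1(S^1)$.

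Form $X'$ by replacing $B\tG$ with $\mathbb{RP}^\infty$, using $\eta$. By Mayer--Vietoris, $y$ is the pullback of a class $y'$ on $X'$ which restricts to the generator times $s$. The map $\Sigma\to\mathbb{RP}^\infty$ factors through the multiplication $\Sigma\to S^1$. So $X'$ receives a map from the double mapping cylinder $X''$ of
\[
Y\longleftarrow\Sigma\times S^1\longrightarrow S^1\times S^1.
\]

Multiplication makes $Y$ a flat circle bundle over a torus, with monodromies $z\mapsto-z$ and $z\mapsto z^{-1}$. The space $X''$ is its fibrewise join with the double cover $S^1\times S^1$ of that torus. Thus $X''$ is the closed $4$-manifold $S(L_1\oplus L_1L_2\oplus L_2)$, where $L_1,L_2$ are independent real line bundles. The classes $[X]$ and $[X'']$ differ in $H_4(X')$ by a class from $\mathbb{RP}^\infty\times S^1$, on which $y'^2$ vanishes. Hence $y'^2[X'']=0$.

On the other hand, $L_1\oplus L_1L_2\oplus L_2$ has $w_1=0$ and $w_2\neq0$. So the second Wu class of $X''$ is dual to a fibre $S^2$, and $y'$ vanishes on the fibre. It follows that $y'|_{X''}$ is pulled back from the base torus. It then vanishes on the double cover $S^1\times S^1$. This contradicts $\eta(\diag(b,1))=1$.
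\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We keep the conventions of Section \ref{sec:gl}. For $b\in V^+$, let $z_b\in\bar H$ denote any class with $\kappa(z_b)=b$.

\subsection{The coinvariants}
Choose a linear retraction $r:V\to V^+$. The reduced chains of $G$ are represented by a complex of free $\F[F^\times]$-modules whose coinvariants compute $H_*(\tG,\GL_1(F))$. The classes $\omega$ and $r\kappa$ define an equivariant map from this complex to $k_2[2]\oplus V^+[3]$. By Lemma \ref{lem:stable}, the lowest homology group of its fibre is $\bar H_0$, in degree $3$. We obtain an exact sequence
\begin{multline}\label{les}
H_4(\tG,\GL_1(F))\to(A_2\otimes k_2)\oplus(V\otimes V^+)\xrightarrow{\ \delta\ }(\bar H_0)_V\\
\to H_3(\tG,\GL_1(F))\to(V\otimes k_2)\oplus V^+.
\end{multline}
The outer maps are induced by $\tilde\omega$ and $\tilde\kappa$, and $\delta(a\otimes b)=\pf az_b$. The last map is injective, by Proposition \ref{prop:inj} and \eqref{real}. So $\delta$ is onto.

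Let $\Phi$ be a linear form on $(\bar H_0)_V$. Write $\Phi\delta=(B,\Theta)$, and extend $\Theta$ to $V\otimes V$ by means of $r$. Then
\begin{equation}\label{rel}
B\tilde\omega+\Theta\tilde\kappa=0\quad\text{on }H_4(\tG).
\end{equation}
Evaluating on $(a|bcd)$ and on $(a|b\xi)$, using \eqref{whit}, gives
\begin{gather}
B(bc;\{a,d\})+B(cd;\{a,b\})+B(db;\{a,c\})=0,\label{t1}\\
\Theta(b,a)=B(\xi;\{a,b\})+B(b\e;\{a,\e\}).\label{t2}
\end{gather}

There are unique alternating forms $B_v$ on $V$, with $B_{v_0}=0$, such that $B(bc;z)=\sum_vB_v(b,c)z_v$. By \eqref{t1} and Lemma \ref{lem:cft}(1), the family
\[
B_v(b,c)d+B_v(c,d)b+B_v(d,b)c\in V_v
\]
comes from an element $g(b,c,d)$ in the span of $b,c,d$. This element is trivial at $v_0$, so it is zero if $b,c,d$ are independent in $V_{v_0}$. As $g$ is trilinear, the spanning principle gives $g=0$. Taking account of $\dim V_v$, we conclude:
\begin{itemize}
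\item if $v$ is dyadic, then $B_v=0$;
\item if $v$ is odd, then $B_v$ is $\beta_v\in\F$ times the nonzero alternating form on $V_v$;
\item if $v$ is real, then $B_v=\psi_v\wedge s_v$ for a linear form $\psi_v$ on $V$.
\end{itemize}

\begin{lem}\label{lem:beta}
If all $\beta_v$ vanish, then $\Phi=0$.
\end{lem}

\begin{proof}
Add to \eqref{rel} the cup products of the $\psi_v\circ\det$ with the relations \eqref{real}. We get a relation $(B',\Theta')$ in which $B'$ vanishes on $\Lambda^2V\otimes k_2$ and $\Theta'=\Theta+\sum\psi_v\otimes s_v$. Put $\phi=B'(\xi;-)$. By \eqref{t2}, $\Theta'(b,a)=\phi\{a,b\}$. So the new relation says that $\phi$ kills the $k_2$-component of $c_1c_2$.

By Lemma \ref{lem:wu}, $\phi(z)=\sum_{v\text{ real}}\phi_vz_v$. Hence $\Theta=\sum(\psi_v+\phi_vs_v)\otimes s_v$, which vanishes on $V\otimes V^+$. Since $\Theta$ factors through $r$, it is zero, and $\psi_v=\phi_vs_v$. So all $B_v$ vanish, and then $B=0$ by \eqref{t2}. As $\delta$ is onto, $\Phi=0$.
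\end{proof}

For $v$ odd, let $z^v\in k_2$ have support $\{v,v_0\}$. Put $e_v=\delta(bc\otimes z^v)$, where $b,c$ form a basis of $V_v$. Then $\Phi(e_v)=\beta_v$ for every $\Phi$. So $e_v$ is independent of the choice of $b,c$, and by Lemma \ref{lem:beta} the $e_v$ span $(\bar H_0)_V$.

By Lemma \ref{lem:res}(1), each $\partial_v$ induces a linear form $\bar\partial_v:(\bar H_0)_V\to P_v/2=\F$. For $a\in V_v$ put $a^*=a+(a,\e)_v\e$. This is an involution of $V_v$, because $(\e,\e)_v=0$.

\begin{prop}\label{prop:coinv}
The $e_v$ form a basis of $(\bar H_0)_V$, and the $\bar\partial_v$ are the coordinate functions. Moreover
\begin{equation}\label{theta}
\bar\partial_v(\pf az_b)=(a^*,b)_v\qquad(a\in V,\ b\in V^+).
\end{equation}
\end{prop}

\begin{proof}
Fix $v$, and let $\Delta=1+\mathfrak m_v\subset F^\times$. The construction of $\partial_v$ applies equally to the subgroup $\det^{-1}(\Delta)$ of $\tG$. So $\bar\partial_v$ is the restriction of a cohomology class of that subgroup. By the analogue of \eqref{les} for $\Delta$, the pair $(B,\Theta)$ attached to $\bar\partial_v$ vanishes on $H_2(\Delta)\otimes k_2$ and on $H_1(\Delta)\otimes V^+$. Since $\Delta$ maps onto $V_w$ for $w\neq v$, we get $\bar\partial_v(e_w)=0$.

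Let $\pi$ be a totally positive uniformizer and $u$ a nonsquare unit at $v$. We claim that $\bar\partial_v(\pf uz_\pi)=1$. The Bockstein of $z_\pi$ is $\{-1,\pi\}$, whose tame symbol is $-1$. By Lemma \ref{lem:res}(2), $\partial_vz_\pi$ is represented by a relative cycle $y$ of $(\SL_2(k),D)$ whose boundary is the nonzero class $(\xi|1)+(\e|\e)+(1|\xi)$ of $H_2(D)$.

The matrix $g=\diag(1,u)$ centralizes $D$, so $g_*y+y$ is an absolute cycle. In $\GL_2(k)$, the homotopy between conjugation by $g$ and the identity makes it homologous to the product of $g$ with the boundary of $y$. This product is
\[
(\xi|u)+(\e|u\e)+(1|u\xi).
\]
By \eqref{whit} over $k$, the class $\kappa$ takes the value $u\neq0$ on it. So $g_*y+y$ generates $H_3(\SL_2(k))$, and hence $P_v/2$. This proves the claim. In particular $\bar\partial_v\neq0$, so $\bar\partial_v(e_v)=1$.

For $b\in V^+$, equation \eqref{t2} now reads
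\[
\Theta(a,b)=\phi\{a,b\}+(a,\e)_v(b,\e)_v,\qquad\phi=B(\xi;-).
\]
The left side vanishes for $a\in V^{\{v\}}$. By Lemma \ref{lem:cft}(2), every $z\in k_2^+$ with $z_v=0$ is a symbol $\{a,b\}$ with $a\in V^{\{v\}}$ and $a,b\in V^+$. So on $k_2^+$ the form $\phi$ is a multiple of $z\mapsto z_v$. The claim shows that the multiple is $1$, which gives \eqref{theta}.
\end{proof}

\subsection{Removing the coinvariants}

\begin{prop}\label{prop:modtwo}
The map $H_0/2\to\bigoplus_{v\ \mathrm{odd}}P_v/2$ is an isomorphism.
\end{prop}

\begin{proof}
By Proposition \ref{prop:coinv} we must show that $\I\bar H_0=0$. By Proposition \ref{prop:nil} it is enough to show that $\I\bar H_0=\I^2\bar H_0$.

Let $\Phi$ be a linear form on $\bar H_0/\I^2\bar H_0$. For $x\in\bar H_0$ we have $\Phi(\pf ax)=\sum_v\psi_v(a)\bar\partial_v(x)$, where $\psi_v(a)=\Phi(\pf ae_v)$ is linear in $a$. Take $x=\pf bz_c$. Since $\pf a$ and $\pf b$ commute, \eqref{theta} gives
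\[
\sum_{v\text{ odd}}\bigl(\psi_v(a)b^*+\psi_v(b)a^*,\,c\bigr)_v=0\quad\text{for all }c\in V^+.
\]
After adding suitable components at the real places, this holds for all $c\in V$. Also $a^*=a$ and $b^*=b$ at almost all $v$. By Lemma \ref{lem:cft}(1), the family $\psi_v(a)b^*+\psi_v(b)a^*$ comes from an element in the span of $a,b$ which is trivial at $v_0$.

That element is zero if $a,b$ are independent in $V_{v_0}$. By the spanning principle, $\psi_v(a)b+\psi_v(b)a=0$ in $V_v$ for all $a,b$. As $\dim V_v=2$, this forces $\psi_v=0$. So $\Phi$ kills $\I\bar H_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The statement about $\bar S$ is Proposition \ref{prop:odd}. The map $\partial$ is $R$-linear on $H_0$ by Lemma \ref{lem:res}(1). Tensor all groups with $\Z_{(2)}$.

The kernel and cokernel of $\partial|_{H_0}$ are $2$-divisible. For the cokernel this follows from Proposition \ref{prop:modtwo}. If $\partial x=0$, the same proposition gives $x=2y$ with $y\in H_0$. By Lemma \ref{lem:res}(3), $\partial y=\partial t$ for some $t\in H_0$ with $2t=0$. Then $x=2(y-t)$, and $y-t$ is in the kernel.

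The kernel and cokernel are also bounded. Take $n$ and $N_v$ from Proposition \ref{prop:bdd}; now $N_v=0$ for dyadic $v$. For $w\neq v$ we have $\partial_w(2N_v)=0$, since $\chi_w\neq\chi_v$. By Proposition \ref{prop:modtwo}, $\partial_v$ maps $H_0$ onto the cyclic group $P_v$. Hence $\partial_v(2N_v)\supset2nP_v$, and $2n$ kills the cokernel. Since $|N_v|\leq|P_v|$, it also kills the kernel of $\partial_v$ on $2N_v$. As $2nH_0\subset\sum2N_v$, the kernel of $\partial|_{H_0}$ is killed by $4n^2$.

A bounded $2$-divisible $\Z_{(2)}$-module is zero.
\end{proof}

Proposition \ref{prop:odd} shows that $H_0$ is torsion, and $q_v+1$ is odd for dyadic $v$. So Theorem \ref{thm:intro} follows from Theorem \ref{thm:main} and (K1).

\section{Some consequences}\label{sec:app}

All the maps $\bar S_v$ and $\partial_v$ factor through the completion at $v$. This gives a local-global principle.

\begin{cor}
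The map
\[
H_3(\SL_2(F),\Z)\to\kind\times\prod_{v\ \mathrm{finite}}H_3(\SL_2(F_v),\Z)
\]
is injective.
\end{cor}

\begin{cor}
If $v(a)$ is even for every finite place $v$, then $\an a$ acts trivially on $H_3(\SL_2(F),\Z)$. In particular $\mathcal O_F^\times$ acts trivially.
\end{cor}

\begin{proof}
For $z\in H$, the class $\pf az$ lies in $H_0$ and is killed by every $\bar S_v$ and every $\partial_v$.
\end{proof}

After inverting $2$ one has $H_0=\I H$. Suslin asked whether this holds integrally \cite[Section 4]{Sah}. It fails for every number field, so it matters that Theorem \ref{thm:intro} is stated for $H_0$.

\begin{cor}
The kernel of $H_3(\SL_2(F),\Z)_{F^\times}\to\kind$ is an infinite elementary abelian $2$-group.
\end{cor}

\begin{proof}
The kernel is the quotient of $(H_0)_V=\bigoplus_{v\text{ odd}}\Z/2$ by the image of $\I H$. The subgroup $\kappa(H)\subset V$ is finite, being a quotient of $\kind/2$. So there are infinitely many odd places at which all its elements are squares. By \eqref{theta}, the image of $\I H$ has zero component at each of these places.
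\end{proof}

\end{document}
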